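\documentclass[12pt]{amsart}

\usepackage{amssymb, amsfonts, amsthm, amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{eg}{Example}[section]

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\done}{\hfill $\triangleleft$}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\s}{\mathcal{S}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pr}{pr}

\title[Separating Schemes and Injective Morphisms]{Separating Schemes\\ and Injective Morphisms to Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

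\begin{document}

\begin{abstract}
A complex projective variety of dimension $n$ can always be mapped injectively to $\PP^{2n+1}$. We study such maps through their separating schemes, and prove that, for every $n\geq1$, some smooth variety of dimension $n$ has no injective morphism to $\PP^{2n}$. In particular, we show that a general curve of genus at least $31$ is not birational to a plane curve whose singularities are all cusps.
\end{abstract}

\maketitle

\section{Introduction}

Telling the points of a variety apart usually takes fewer functions than embedding it. In Invariant Theory, this observation underlies the separating invariants of Derksen and Kemper \cite{DK}. In projective geometry, it leads to the problem of finding the smallest projective space into which a given variety $X$ maps injectively \cite{DJ2,Go}. If $X$ has dimension $n$, then its secant variety has dimension at most $2n+1$, and so linear projection gives an injective morphism $X\rightarrow\PP^{2n+1}$. It is classical that $2n+1$ cannot be lowered for embeddings of smooth varieties, because the double point formula gives an obstruction. That formula does not rule out injective morphisms, since the double points it counts may all be absorbed by singularities of the image.

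This leaves the question of whether $\PP^{2n}$ always suffices (see \cite{Go}). For $n=1$, it is the old question of whether every complex curve is birational to a \emph{cuspidal} plane curve, that is, one with a single branch at each point (see \cite{Pi}). As far as we know, the question has remained open for smooth varieties in every dimension. We answer it in all dimensions:

\begin{thm}\label{main}
For every $n\geq 1$, there is a smooth complex projective variety of dimension $n$ which has no injective morphism to $\PP^{2n}$.
\end{thm}

Our starting point is an idea of Dufresne \cite{Du}. She replaces a set of invariants by its \emph{separating scheme}, which consists of the pairs of points that the invariants fail to distinguish. When the orbits of a finite group are separated, this scheme is the union of the graphs of the group elements. A small separating set cuts out this union by few equations, and that constrains its geometry. Dufresne obtains her constraint from Hartshorne's Connectedness Theorem. Dufresne and Jeffries used local cohomology instead, first for finite groups \cite{DJ1}, and then for injective maps from toric varieties \cite{DJ2}. G\"orlach \cite{Go} used connectedness theorems to show that an injection $X\rightarrow\PP^s$ given by sections of a proper power of a line bundle must have $s\geq 2n$.

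These methods stop at $2n$. For a map to $\PP^{2n}$, the separating scheme has expected dimension zero, and connectedness theorems no longer apply. We keep Dufresne's strategy, but we draw the constraint from the Chow group of zero-cycles. This proves Theorem \ref{main} for $n\geq2$, and it applies equally well to the orbits of a finite group:

\begin{thm}\label{blowup}
Let $Y$ be a smooth projective variety of dimension $n\geq2$ with $H^1(Y,\OO_Y)=0$, and let $G$ be a finite, possibly trivial, group of automorphisms of $Y$. Suppose that $H^0(Y,K_Y)^G$ has dimension at least $2$, or that it is nonzero and $n$ is even. Let $X$ be the blow-up of $Y$ along the orbits of $r\geq2$ very general points. Then, for every $G$-invariant morphism $X\rightarrow\PP^{2n}$, at least $r$ orbits have the same image as some other orbit.
\end{thm}

For instance, a K3 surface blown up at two very general points does not inject into $\PP^4$. Example \ref{K3} shows that one point is not enough. The proof relies on the method of Mumford \cite{Mu} and Roitman \cite{Ro} for detecting zero-cycles with holomorphic forms. Zero-cycles were used earlier by Bloch, Murthy, and Szpiro \cite{BMS} to obstruct closed embeddings of smooth affine varieties in $\CC^{2n}$.

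Curves need a second argument, since blowing up does not change them. We measure the failure of injectivity of a morphism $f$ by
\[\nu(f)=\sum_{y\in f(X)}\bigl(|f^{-1}(y)|-1\bigr).\]

\begin{thm}\label{curves}
Let $C$ be a general curve of genus $g\geq31$. Then every morphism $f:C\rightarrow\PP^2$ satisfies
\[\nu(f)\geq\frac{2}{27}\left(g^2-30g-9\right)>0.\]
In particular, $C$ is not birational to a cuspidal plane curve.
\end{thm}

Here ``general'' refers to a dense Zariski open subset of the moduli space $M_g$, so there are examples defined over number fields. The bound is asymptotically within a factor of $3$ of the truth (Example \ref{nodal}). The closest earlier results known to us are due to Piene \cite{Pi} and Tono \cite{To}. Piene proved that a general canonical curve of genus $4$ in $\PP^3$ has no cuspidal projection, a statement about one linear system. Tono proved that a cuspidal plane curve of genus $g$ has at most $(21g+17)/2$ cusps. Like Tono, we use the logarithmic Bogomolov--Miyaoka--Yau inequality. The new ingredient is a sharp lower bound for the volume of $K_S+C$ when a general curve $C$ lies on a rational surface $S$ (Theorem~\ref{volume}).

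Theorem \ref{curves} also settles the affine version of the question for curves:

\begin{cor}\label{affine}
There is a smooth affine curve whose points cannot be separated by two regular functions.
\end{cor}

Section \ref{defn} defines the separating scheme of a morphism and derives two constraints from it. The first is used in Section \ref{higher} to prove Theorem \ref{blowup}. The second is used in Section \ref{curve} to prove Theorem \ref{curves}, which completes the proof of Theorem \ref{main}. Both of these sections end with examples and with questions that remain open.

\section{Separating Schemes of Morphisms}\label{defn}

We begin by fixing notation and adapting the definition of \cite{Du} to projective varieties. Varieties are irreducible and defined over $\CC$. A property holds for a \emph{very general} point of a variety if it holds outside a countable union of proper closed subsets. We write $\CH_0$ for the group of zero-cycles modulo rational equivalence, and $\chi$ for the topological Euler characteristic. The \emph{volume} of a divisor $D$ on a normal projective surface is
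\[\vol(D)=\limsup_{k\rightarrow\infty}\frac{2h^0(kD)}{k^2}.\]
It equals $D^2$ when $D$ is nef, and it does not decrease when an effective divisor is added to $D$.

\begin{defn}
The \emph{separating scheme} of a morphism $f:X\rightarrow\PP^s$ is the reduced closed subscheme $\s_f=(X\times_{\PP^s}X)_{\mathrm{red}}$ of $X\times X$. If a finite group $G$ acts on $X$, we put
\[\s_G(X)=\bigcup_{\gamma\in G}\{(x,\gamma x)\mid x\in X\}.\]
\end{defn}

As in Proposition 3.1 of \cite{Du}, a $G$-invariant morphism $f$ separates the orbits exactly when $\s_f=\s_G(X)$. In particular, $f$ is injective exactly when $\s_f$ is the diagonal $\Delta_X$, and $\nu(f)$ is finite exactly when $\s_f\setminus\Delta_X$ is finite.

The first constraint says that, for a map to $\PP^{2n}$, the separating scheme must carry a specific zero-cycle. Like connectedness, this condition depends only on the underlying set. It is therefore unaffected by the singularities of the image.

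\begin{thm}\label{cycle}
Let $X$ be a smooth projective variety of dimension $n$, let $f:X\rightarrow\PP^{2n}$ be a morphism, and let $H$ be the pullback of the hyperplane class. Then the class $H^n\times H^n\in\CH_0(X\times X)$ is represented by a cycle supported on $\s_f$.
\end{thm}

\begin{proof}
Let $h$ be the hyperplane class. In the Chow ring of $\PP^{2n}\times\PP^{2n}$, the diagonal has class $\sum_{i=0}^{2n}h^i\times h^{2n-i}$. This sum therefore restricts to zero on the complement of the diagonal. The morphism $f\times f$ sends $U=(X\times X)\setminus\s_f$ into that complement, so $\sum_i H^i\times H^{2n-i}$ restricts to zero on $U$. Since $H^i=0$ for $i>n$, the only term left is $H^n\times H^n$. The exact sequence
\[\CH_0(\s_f)\longrightarrow\CH_0(X\times X)\longrightarrow\CH_0(U)\]
(Proposition 1.8 in \cite{Fu}) gives the result.
\end{proof}

\begin{rem}\label{fp}
If $f$ is injective, then projecting to one factor identifies the cycle: $H^n\times H^n=\deg(H^n)\,\Delta_*(H^n)$, where $\Delta$ is the diagonal embedding. For the canonical class of a curve, the difference of the two sides is the cycle studied by Green and Griffiths \cite{GG}. On a curve, the relation holds whenever $H$ is a multiple of a point. Thus, Theorem \ref{cycle} alone cannot prove Theorem \ref{curves}.
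\end{rem}

The second constraint concerns curves. Here the set $\s_f$ determines the Euler characteristic of the complement of the image. We use the logarithmic Bogomolov--Miyaoka--Yau inequality in the following form (\cite{KNS}, see also \cite{La}). Let $(Z,B)$ be a log canonical projective surface pair such that $B$ is reduced, $Z\setminus B$ is smooth, and $K_Z+B$ is nef and big. Then
\begin{equation}\label{bmy}
(K_Z+B)^2\leq 3\chi(Z\setminus B).
\end{equation}
The next statement is a standard consequence, familiar from the theory of cuspidal curves.

\begin{thm}\label{upper}
Let $C$ be a smooth projective curve of genus $g\geq1$, and let $f:C\rightarrow\PP^2$ be a morphism with $\nu(f)$ finite. Then $C$ embeds in a smooth projective rational surface $S$ in such a way that
\[\vol(K_S+C)\leq3\bigl(2g+1+\nu(f)\bigr).\]
\end{thm}

\begin{proof}
The morphism $f$ is birational onto its image. By blowing up points over $f(C)$, we obtain a surface $S$ on which the reduced total transform $D$ of $f(C)$ has simple normal crossings. The divisor $D$ is connected, and $C$ is one of its components. Its complement is the affine surface $U=\PP^2\setminus f(C)$, and
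\[\chi(U)=3-\bigl(2-2g-\nu(f)\bigr)=2g+1+\nu(f).\]
It suffices to show that $\vol(K_S+D)\leq3\chi(U)$, and we may assume that $K_S+D$ is big.

Run the minimal model program for $(S,D)$. Each step $(Z,B)\rightarrow(Z',B')$ contracts a smooth rational curve $E$, preserves the volume of the log canonical divisor, and produces a log canonical pair \cite{KM}. In particular, $C$ is never contracted, and the boundary stays connected. We show by induction that the complement of the boundary is an open subset of $U$ with Euler characteristic at most $\chi(U)$.

If $E\subset B$, then $E$ meets another component of $B$, so $Z'\setminus B'\cong Z\setminus B$. If $E\not\subset B$, then $E$ meets $B$, because $U$ contains no complete curve. Hence, $Z'\setminus B'$ is obtained from $Z\setminus B$ by removing $E\setminus B$. Distinct points of $E\cap B$ give distinct analytic branches of $B'$ at the image of $E$. The reduced boundary of a log canonical surface pair has at most two branches at each point (Theorem 4.15 in \cite{KM}), and so $\chi(E\setminus B)\geq0$. This completes the induction. The theorem follows by applying \eqref{bmy} to the last pair.
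\end{proof}

\section{Injective Morphisms from Blow-ups}\label{higher}

This section contains the proof of Theorem \ref{blowup}, followed by examples. We use two results of Mumford \cite{Mu} and Roitman \cite{Ro} (see also Chapter 10 of \cite{Vo}). Let $W$ be a smooth projective variety, let $u_1,\ldots,u_k$ be morphisms from a projective variety $B$ to $W$, and let $c_1,\ldots,c_k$ be integers.
\begin{enumerate}
\item[(M1)] The set of $b\in B$ such that $\sum_ic_i[u_i(b)]=0$ in $\CH_0(W)$ is a countable union of closed subvarieties.
\item[(M2)] If $B$ is smooth and this set is all of $B$, then $\sum_ic_iu_i^*\eta=0$ for every holomorphic form $\eta$ of positive degree on $W$.
\end{enumerate}

The main step is to find zero-cycles which cannot be moved onto a separating scheme:

\begin{prop}\label{immovable}
Let $Y$ and $G$ be as in Theorem \ref{blowup}, let $r\geq2$, and let $Z$ be a proper closed subset of $Y\times Y$. Then a very general point $(p_1,\ldots,p_r)$ of $Y^r$ has the following property. For all nonzero integers $a_1,\ldots,a_r$, and for every union $Q$ of at most $r-1$ orbits in $Y$, the cycle
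\[\zeta=\sum_{i\neq j}\ \sum_{\gamma,\gamma'\in G}a_ia_j\,[(\gamma p_i,\gamma'p_j)]\]
is not rationally equivalent to a cycle supported on $Z\cup(Q\times Q)$.
\end{prop}

\begin{proof}
If the property fails, then there is a relation
\begin{equation}\label{relation}
\zeta=\sum_{k,l=1}^{r-1}\ \sum_{\gamma,\gamma'\in G}c_{kl\gamma\gamma'}[(\gamma q_k,\gamma'q_l)]+\sum_{m=1}^Md_m[z_m]
\end{equation}
in $\CH_0(Y\times Y)$, with $q_k\in Y$, $z_m\in Z$, and integer coefficients. There are countably many choices for $M$ and the integers $a_i$, $c_{kl\gamma\gamma'}$, and $d_m$, so we may fix them. By (M1), the solutions of \eqref{relation} form a countable union of closed subvarieties of $Y^r\times Y^{r-1}\times Z^M$. It suffices to show that none of these dominates $Y^r$. Suppose one does, and let $B$ be a resolution of it. We write $p:B\rightarrow Y^r$, $q:B\rightarrow Y^{r-1}$, and $z_m:B\rightarrow Y\times Y$ for the projections.

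Choose nonzero forms $\omega,\omega'\in H^0(Y,K_Y)^G$, equal if $n$ is even and linearly independent if $n$ is odd. The form $\eta=\pr_1^*\omega\wedge\pr_2^*\omega'$ on $Y\times Y$ has top degree and is invariant under $G\times G$. Let $\iota$ be the involution exchanging the factors, and put $\theta=\eta+\iota^*\eta$. Under the K\"unneth isomorphism, $\theta$ corresponds to $\omega\otimes\omega'+(-1)^n\omega'\otimes\omega$, so it is nonzero.

Apply (M2) to the relation \eqref{relation} and the form $\eta$. As $\dim Z<2n$, each $z_m^*\eta$ vanishes. We obtain
\[p^*\Theta=q^*\Theta',\qquad\text{where}\quad\Theta=|G|^2\sum_{i<j}a_ia_j\pr_{ij}^*\theta,\]
and $\Theta'$ is some $2n$-form on $Y^{r-1}$.

Take a general point $b\in B$, with $p(b)=(p_1,\ldots,p_r)$. Then $dp$ is surjective at $b$, and $\theta$ is nonzero at $(p_i,p_j)$ for all $i\neq j$. Since $dq$ has smaller rank than $dp$, there is a tangent vector $w$ at $b$ with $dq(w)=0$ and $v=dp(w)\neq0$. The contraction of $q^*\Theta'$ with $w$ is zero. As $dp$ is surjective, the contraction of $\Theta$ with $v$ is also zero.

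Write $v=(v_1,\ldots,v_r)$, with $v_i$ in the tangent space $T_i$ of $Y$ at $p_i$. Choose $i$ with $v_i\neq0$, and choose $j\neq i$. We evaluate $\Theta$ on the following $2n$ vectors: $v$, then $n-1$ vectors of $T_i$ which complete $v_i$ to a basis, and then a basis of $T_j$. Since $n\geq2$, this list contains a vector of $T_i$ and a vector of $T_j$. Thus, for any pair $\{k,l\}\neq\{i,j\}$, the projection $\pr_{kl}$ kills a vector in the list, and the corresponding term of $\Theta$ contributes zero. The term for $\{i,j\}$ contributes a nonzero multiple of the value of $\theta$ on a basis of $T_i\oplus T_j$. This is nonzero, a contradiction.
\end{proof}

We now compare these cycles with the one provided by Theorem \ref{cycle}.

\begin{proof}[Proof of Theorem \ref{blowup}]
Since $H^1(Y,\OO_Y)=0$, the group $\Pic(Y)$ is countable. For each $A\in\Pic(Y)$, fix a zero-cycle representing $A^n$, let $T_A$ be its support, and put
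\[Z_A=\s_G(Y)\cup(T_A\times Y)\cup(Y\times T_A).\]
As $\s_G(Y)$ is a finite union of graphs, $Z_A$ is a proper closed subset of $Y\times Y$. Very general points $p_1,\ldots,p_r$ have distinct free orbits, and they satisfy Proposition \ref{immovable} for all the sets $Z_A$ at once. Let $\pi:X\rightarrow Y$ be the blow-up of their orbits, and let $E_i$ be the sum of the exceptional divisors over the orbit of $p_i$.

Let $f:X\rightarrow\PP^{2n}$ be a $G$-invariant morphism, and suppose that fewer than $r$ orbits have the same image as another orbit. Let $Q\subset Y$ be the image of the union of these orbits. Then
\[(\pi\times\pi)(\s_f)\subset\s_G(Y)\cup(Q\times Q).\]
Moreover, $f$ has finite fibres, so $H=f^*\OO(1)$ is ample. Since $H$ is also $G$-invariant, we have $H=\pi^*A-\sum_ib_iE_i$ for some $A\in\Pic(Y)$ and some positive integers $b_i$. Setting $a_i=b_i^n$, we get
\[\pi_*(H^n)=A^n-\sum_{i=1}^r\sum_{\gamma\in G}a_i[\gamma p_i].\]

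By Theorem \ref{cycle}, the class $\pi_*(H^n)\times\pi_*(H^n)$ is represented by a cycle supported on $\s_G(Y)\cup(Q\times Q)$. Expand this product. The terms involving $A^n$ are supported on $Z_A$. So are the terms $[(\gamma p_i,\gamma'p_i)]$, which lie on the graphs. The remaining terms add up to the cycle $\zeta$ of Proposition \ref{immovable}. Thus, $\zeta$ is rationally equivalent to a cycle supported on $Z_A\cup(Q\times Q)$, which contradicts the choice of the points $p_i$.
\end{proof}

The hypotheses of Theorem \ref{blowup} can be met in every dimension $n\geq2$, and for every finite group.

\begin{eg}\label{hypersurface}
Let $Y\subset\PP^{n+1}$ be a smooth hypersurface of degree $n+3$, with $n\geq2$. Then $H^1(Y,\OO_Y)=0$ and $h^0(K_Y)=n+2$. Hence, the blow-up of $Y$ at two very general points has no injective morphism to $\PP^{2n}$.

More generally, the Godeaux--Serre construction \cite{Se} gives free actions of any finite group $G$ on smooth complete intersections $Y$ of dimension $n$ and arbitrarily large degrees. Comparing the holomorphic Euler characteristics of $Y$ and $Y/G$ gives
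\[1+(-1)^nh^0(K_Y)=|G|\left(1+(-1)^n\dim H^0(Y,K_Y)^G\right).\]
So Theorem \ref{blowup} applies once the degrees are large enough.
\done
\end{eg}

\begin{eg}\label{K3}
Let $Y\subset\PP^5$ be a smooth intersection of three quadrics which contains no line. It is a K3 surface. A line meeting $Y$ in a scheme of length at least $3$ would lie on all three quadrics, so there is no such line. Projection from any point $p\in Y$ therefore maps the blow-up of $Y$ at $p$ injectively to $\PP^4$. By Theorem \ref{blowup}, the blow-up at two very general points has no injective morphism to $\PP^4$.
\done
\end{eg}

On a rationally connected variety all points are rationally equivalent, and Theorem \ref{cycle} gives no obstruction. We do not know whether every smooth rational variety of dimension $n$ injects into $\PP^{2n}$.

\section{Injective Morphisms from Curves}\label{curve}

We turn to Theorem \ref{curves}. By Theorem \ref{upper}, a nearly injective map to the plane puts the curve on a rational surface where $K_S+C$ has volume linear in the genus. We show that, for a general curve, this volume is always at least quadratic:

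\begin{thm}\label{volume}
Let $C$ be a general curve of genus $g\geq7$. For every embedding of $C$ in a smooth projective rational surface $S$,
\[\vol(K_S+C)\geq\frac29\,g(g-3)+1.\]
\end{thm}

The proof rests on two propositions. We write $\FF_e$ for the Hirzebruch surface, $F$ for a fibre of its ruling, and $\Sigma$ for a section with $\Sigma^2=-e$. The first proposition is a version of Iitaka's $\#$-minimal models \cite{Ii}; we include a proof.

\begin{prop}\label{model}
Let $C$ be a smooth curve of positive genus on a smooth projective rational surface $S$, and suppose that $C\cdot E\geq2$ for every $(-1)$-curve $E$. Then there are a sequence of point blow-ups $S=S_N\rightarrow\cdots\rightarrow S_0$ and a rational number $\tau$ with the following properties. Write $K_i$ for the canonical class of $S_i$, $C_i$ for the image of $C$ in $S_i$, and $m_i$ for the multiplicity of $C_{i-1}$ at the centre of the $i$-th blow-up. Then
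\[\tau\geq m_1\geq\cdots\geq m_N\geq2\quad\text{if }N>0,\]
and one of the following holds:
\begin{enumerate}
\item[(a)] $S_0=\PP^2$, and $C_0$ has degree $3\tau$;
\item[(b)] $S_0=\FF_e$, $C_0\cdot F=2\tau$, and $C_0+\tau K_0\equiv bF$, where $2b$ is a nonnegative integer.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $S\neq\PP^2$. Among the fibrations $S\rightarrow\PP^1$ with general fibre $\PP^1$, choose one whose degree $a$ on $C$ is least. A fibre has degree $-2$ against the canonical class. In a singular fibre, the only components of negative canonical degree are $(-1)$-curves, so their multiplicities add up to at least $2$. One of them therefore has intersection number at most $a/2$ with $C$. Contracting it and repeating, we reach a surface $\FF_e$, and all the multiplicities are at most $a/2$.

Let $C'$ be the image of $C$ in $\FF_e$. The class $C'+\frac a2K_{\FF_e}$ is orthogonal to $F$, so it equals $bF$, where
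\begin{equation}\label{b}
b=C'\cdot\Sigma+\frac a2(e-2).
\end{equation}
If $b\geq0$, we are in case (b), with $\tau=a/2$. This holds if $e\geq2$. It also holds if $e=0$, because $\Sigma$ is then a fibre of the other ruling, and $C'\cdot\Sigma\geq a$ by the choice of $a$.

It remains to treat the case where $e=1$ and $m=C'\cdot\Sigma<a/2$. Contracting $\Sigma$ gives a plane curve of degree $d=a+m$, and $m<d/3$. Suppose that a point of $\PP^2$ blown up by $S\rightarrow\PP^2$ has multiplicity $m'$ on this curve. The lines through it define a fibration of $S$ of degree $d-m'$ on $C$, so $m'\leq m$. Multiplicities do not increase on passing to infinitely near points. Hence, they are all less than $d/3$, and we are in case (a), with $\tau=d/3$.

In both cases, factor $S\rightarrow S_0$ by always blowing up an available centre of largest multiplicity. Then $m_1\geq\cdots\geq m_N$. Finally, $m_N$ is the intersection number of $C$ with the last exceptional curve, so $m_N\geq2$.
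\end{proof}

The second proposition is a count of parameters. It uses the following bound of Arbarello and Cornalba (\cite{AC}, see also Section 2 of \cite{DS}). Consider an irreducible locally closed subset of a linear system on a smooth projective surface $T$, consisting of integral curves $C'$ of geometric genus $g$. Its dimension is at most $h^0(L)$, where $L$ is the normal sheaf, modulo torsion, of the map from the normalization of a general member to $T$. This $L$ is a line bundle, and
\begin{equation}\label{ac}
\deg L\leq 2g-2-K_T\cdot C'.
\end{equation}

\begin{prop}\label{count}
Let $g\geq7$, let $S_0$ be $\PP^2$ or $\FF_e$, and let $D$ be a divisor on $S_0$, with $D\cdot F\geq3$ in the second case. Then a general curve $C$ of genus $g$ has the following property. Let $C_0\in|D|$ be an integral curve with normalization $C$, let $T\rightarrow S_0$ be a sequence of point blow-ups with $K_T^2\geq7-g$, and let $C'$ be the strict transform of $C_0$. Then
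\begin{equation}\label{moduli}
K_T\cdot(C'+2K_T)\leq12-2g.
\end{equation}
\end{prop}

\begin{proof}
The number $j$ of blow-ups is at most $g+2$, so we may fix it. Put $k_0=K_{S_0}^2$ and $k=K_T^2=k_0-j$. Sequences of $j$ blow-ups of $S_0$, with infinitely near centres allowed, are parametrized by a variety $B$ of dimension $2j$. Let $W\subset B\times|D|$ be the constructible set of pairs $(T,C_0)$ such that $C_0$ is integral of geometric genus $g$ and \eqref{moduli} fails. After stratifying $W$, normalization defines a morphism from each stratum to $M_g$. We must show that the image of $W$ is not dense.

Fix $T$. The strict transforms $C'$ of the curves in the fibre of $W$ over $T$ lie in finitely many linear systems, and they satisfy $-K_T\cdot C'\leq2g-13+2k$. By \eqref{ac}, the corresponding line bundles $L$ have degree at most $4g-15+2k$. Since $k\geq7-g$, this number is at least $2g-1$. So $L$ is a subsheaf of a nonspecial line bundle of degree $4g-15+2k$, and $h^0(L)\leq3g-14+2k$. Therefore,
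\[\dim W\leq2j+3g-14+2k=3g-14+2k_0.\]

The connected group $\Aut^0(S_0)$ acts on $W$ and preserves the fibres of $W\rightarrow M_g$. It has dimension $8$ for $\PP^2$, and at least $6$ for $\FF_e$; in both cases, its dimension is at least $2k_0-10$. An element fixing $C_0$ pointwise is the identity. Indeed, on $\PP^2$ the curve $C_0$ is not a line, and on $\FF_e$ it meets a general fibre in at least three points. Since curves of genus $g$ have finite automorphism groups, all stabilizers are finite. Thus, the image of $W$ has dimension at most
\[(3g-14+2k_0)-(2k_0-10)=3g-4<\dim M_g.\qedhere\]
\end{proof}

Proposition \ref{count} controls only about $g$ of the blow-ups leading to $S$, and there may be many more. A convexity argument shows that it is enough to control those of largest multiplicity.

\begin{proof}[Proof of Theorem \ref{volume}]
Contracting a $(-1)$-curve $E$ with $C\cdot E\leq1$ keeps $C$ smooth. It also preserves $\vol(K_S+C)$, because $K_S+C$ is the pullback of the new adjoint divisor plus $(1-C\cdot E)E$. So we may assume that $C\cdot E\geq2$ for all $(-1)$-curves $E$. Then $K_S+C$ is nef. Indeed, it is effective, since $S$ is rational and $g>0$, and it has degree $2g-2$ on $C$. A curve of negative degree against it would therefore be a $(-1)$-curve disjoint from $C$. Put
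\[\lambda=\vol(K_S+C)=(K_S+C)^2,\qquad s=K_S\cdot(K_S+C)=\lambda-2g+2.\]

We apply Proposition \ref{model} and use its notation, setting $b=0$ in case~(a). By the Brill--Noether theorem \cite{GH}, every pencil on a general curve has degree at least $(g+2)/2$, and every net has degree at least $(2g+6)/3$. As $g\geq7$, in both cases we have
\begin{equation}\label{tau}
\tau\geq\tau_0:=\frac{2g+6}{9}>2.
\end{equation}

For $1\leq t\leq\tau$, define
\[\psi(t)=K_0\cdot(C_0+tK_0)+\sum_{i=1}^N\max(m_i-t,0).\]
This function is convex and piecewise linear, with integer slopes and with breaks only at integers. For $0\leq j\leq N$, we have
\begin{equation}\label{partial}
K_j\cdot(C_j+tK_j)=K_0\cdot(C_0+tK_0)+\sum_{i=1}^j(m_i-t).
\end{equation}
In particular, $\psi(1)=s$. Since every $m_i$ is at most $\tau$, we also have $\psi(\tau)=-2b$. Moreover, $(C_0+\tau K_0)^2=0$, and so
\[2\int_1^\tau\psi(t)\,dt=-(C_0+K_0)^2+\sum_{i=1}^N(m_i-1)^2=-\lambda.\]
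On each of the intervals $[1,t]$ and $[t,\tau]$, the graph of $\psi$ lies below its chord. Hence, for $1\leq t\leq\tau$,
\begin{equation}\label{chord}
-\lambda\leq(t-1)s+(\tau-1)\psi(t)-2b(\tau-t).
\end{equation}

Suppose that $\lambda<\frac29g(g-3)+1$. We first show that $(S_0,|C_0|)$ then belongs to a finite list depending only on $g$. Both $\lambda$ and $|s|$ are bounded in terms of $g$. The function $\psi$ is not identically zero, since that would force $\lambda=s=0$. As its integral is not positive, its minimum is negative. Let $t_0$ be the first point where the minimum is attained. Either $t_0$ is an integer or $t_0=\tau$, so $\psi(t_0)$ is an integer, and $\psi(t_0)\leq-1$. On $[1,t_0]$, all slopes are at most $-1$. It follows that $\psi(t_1)\leq-1$ for $t_1=\min(t_0,|s|+2)$. Taking $t=t_1$ in \eqref{chord}, and then $t=1$, we obtain
\[\tau\leq1+\lambda+|s|(|s|+1),\qquad 2b\leq s+\lambda.\]
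In case (b), equation \eqref{b} also gives $e\leq2+b/\tau$. Thus, there are finitely many possibilities for $\tau$, $b$, and $e$, and hence for $(S_0,|C_0|)$. In case~(b), $C_0\cdot F>4$ by \eqref{tau}. As $C$ is general, we may therefore assume that it satisfies Proposition \ref{count} for every pair in this list.

Next, we find a value $t$, with $2\leq t\leq\tau$, such that
\begin{equation}\label{negative}
\psi(t)\leq-2-t(g-7).
\end{equation}
If $K_S^2\geq7-g$, take $t=2$. Then $\psi(2)=K_S\cdot(C+2K_S)$ by \eqref{partial}, and \eqref{negative} is the inequality \eqref{moduli} for $T=S$. Otherwise, there is an index $j\geq1$ with $K_j^2=7-g$, and we take $t=m_j$. Since the multiplicities are nonincreasing, \eqref{partial} and the inequality \eqref{moduli} for $T=S_j$ give
\[\psi(t)=K_j\cdot(C_j+2K_j)+(t-2)K_j^2\leq12-2g-(t-2)(g-7),\]
which is \eqref{negative}.

Finally, we substitute \eqref{negative} and $s=\lambda-2g+2$ into \eqref{chord}, and use $b\geq0$ and \eqref{tau}. This yields
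\[t\lambda\geq(t-1)(2g-2)+(\tau_0-1)\bigl(2+t(g-7)\bigr).\]
Since $t\geq2$ and $\tau_0\leq g$, it follows that
\begin{align*}
\lambda&\geq2g-2+(\tau_0-1)(g-7)-\frac2t(g-\tau_0)\\
&\geq\tau_0(g-6)+5=\frac29\,g(g-3)+1.
\end{align*}
This contradicts our assumption on $\lambda$.
\end{proof}

The remaining results of the introduction now follow.

\begin{proof}[Proof of Theorem \ref{curves}]
We may assume that $\nu(f)$ is finite. Theorems \ref{upper} and \ref{volume} give
\[\frac29\,g(g-3)+1\leq3\bigl(2g+1+\nu(f)\bigr),\]
that is, $\nu(f)\geq\frac2{27}(g^2-30g-9)$. The right-hand side is positive for $g\geq31$. The normalization of a cuspidal plane curve is an injective morphism to $\PP^2$, so $C$ is not birational to such a curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{curves} covers the case $n=1$, and Example \ref{hypersurface} covers the case $n\geq2$.
\end{proof}

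\begin{proof}[Proof of Corollary \ref{affine}]
Let $C$ be as in Theorem \ref{curves}, and let $p\in C$. An injective morphism $C\setminus\{p\}\rightarrow\CC^2$ extends to a morphism $C\rightarrow\PP^2$. Being nonconstant, the extension sends $p$ to the line at infinity. It is therefore injective, which is impossible.
\end{proof}

Nodal plane models show how close these bounds are to the truth.

\begin{eg}\label{nodal}
Let $g=3k$, with $k\geq3$. A general curve $C$ of genus $g$ is birational to a nodal plane curve of degree $d=2k+2$ \cite{EH}. This curve has $2k^2-2k$ nodes, so its normalization $f$ satisfies
\[\nu(f)=\frac29\,g(g-3).\]
This is asymptotically three times the bound in Theorem \ref{curves}.

Let $S$ be the blow-up of the nodes, and let $H$ be the pullback of a line. Then $C+2K_S\sim(d-6)H$ is nef, so $C\cdot E\geq2$ for every $(-1)$-curve $E$. As above, $K_S+C$ is nef, and
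\[\vol(K_S+C)=(d-3)^2-(2k^2-2k)=\frac29\,g(g-3)+1.\]
Thus, Theorem \ref{volume} is sharp whenever $3$ divides $g$.
\done
\end{eg}

\begin{eg}
Some generality assumption is needed in every genus. A hyperelliptic curve has a smooth affine model $y^2=P(x)$, with $P$ of degree $2g+1$, which omits a single point. As in the proof of Corollary \ref{affine}, the functions $x$ and $y$ define an injective morphism to $\PP^2$.
\done
\end{eg}

Every curve of genus at most $3$ is hyperelliptic or isomorphic to a smooth plane curve, and so it injects into $\PP^2$. The least genus of a curve with no injective morphism to $\PP^2$ therefore lies between $4$ and $31$. We do not know its value.

\end{document}
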